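\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\proj}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mg}{\mathcal{M}_{g}}

\begin{document}

\title{General curves as hyperplane sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a general curve of genus $g\geq 4$ is a hyperplane section
of a projective surface not covered by lines if and only if $g\leq 13$.
No condition is imposed on the embedding of the curve
or on the singularities of the surface.
In the extremal genus $13$, the surface is birational to a double plane,
and it exists because a certain theta characteristic
on a nodal plane curve of degree $11$ is odd.
We also show that it is never smooth.
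\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $C$ be a smooth complex projective curve of genus $g\geq 4$.
An \textit{extension} of $C$ is an integral surface $\Sigma\subset\proj^{N}$
together with a hyperplane $H$ such that the scheme $\Sigma\cap H$ is isomorphic to $C$.
Cones and scrolls provide extensions of every curve,
so we call an extension \textit{trivial} when $\Sigma$ is covered by lines.
Deciding which varieties have nontrivial extensions
is a classical problem of projective geometry (see the survey \cite{Lo}).
In this paper we solve it for curves with general moduli,
all embeddings being allowed.

\begin{theorem}[\S \ref{ssec: proof}]\label{thm: main}
A general curve of genus $g\geq 4$ has a nontrivial extension
if and only if $g\leq 13$.
\end{theorem}

Here \textit{general} refers to a dense Zariski open set of the moduli space $\Mg$,
and \textit{very general} will refer to the complement of countably many proper subvarieties.

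For the canonical embedding the answer has long been known.
A general canonical curve is a section of a $K3$ surface
when $g\leq 9$ or $g=11$ (Mukai \cite{Mu}, Mori-Mukai \cite{MM}).
In the other genera the Wahl map is surjective,
which obstructs extension (\cite{Wa}, \cite{CHM}, \cite{Lo}).
For arbitrary embeddings, the standard obstruction is that
a nontrivial extension of the general curve makes $\Mg$ uniruled.
This excludes $g\geq 22$ (\cite{HM}, \cite{EH2}, \cite{FJP})
and, by recent work of Farkas \cite{Fa}, $g=19, 20$.
It says nothing for $g\leq 16$, where $\Mg$ is uniruled (\cite{Ve}, \cite{FV}).
Theorem \ref{thm: main} shows that extensions persist
for two genera beyond the $K3$ range
and stop at least three genera before uniruledness does.

The upper bound is a statement on linear systems.

\begin{theorem}[\S \ref{sec: bound}]\label{thm: bound}
Let $C$ be a very general curve of genus $g\geq 12$
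on a smooth projective surface $S$ not birational to $C\times\proj^{1}$.
Suppose that $\dim |C|\geq 4$.
Then $q(S)=0$, and the minimal model $Z$ of $S$ is one of the following.

$(1)$ $g=12$, and $Z$ is a properly elliptic surface with $p_{g}=2$.

$(2)$ $g=12$, and $Z$ is of general type with $p_{g}=3$ and $K_{Z}^{2}\leq 4$.

$(3)$ $g=13$, and $Z$ is of general type with $p_{g}=3$ and $K_{Z}^{2}=2$.

\noindent
In $(2)$ and $(3)$ we have $\dim|C|=4$ and $C^{2}=g$,
and the curves contracted by $S\to Z$ are disjoint from $C$.
\end{theorem}

In the other direction we construct extensions in the two surviving genera.

\begin{theorem}[\S \ref{sec: double plane}]\label{thm: existence}
For $g=12, 13$, a very general curve of genus $g$ has a nontrivial extension
$\Sigma\subset\proj^{4}$ of degree $g$.
\end{theorem}

We take a nodal plane model of $C$ of degree $g-2$
and look for a double plane, branched along an octic,
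in which the two branches at each node are separated.
This is a linear problem.
For $g=12$ it has more unknowns than equations.
For $g=13$ it has $32$ unknowns and $32$ equations,
and a nonzero solution is forced by parity.

If the surface is required to be smooth, the answer changes.

\begin{corollary}[\S \ref{ssec: proof}]\label{cor: smooth}
A general curve of genus $g$ has a smooth nontrivial extension when $4\leq g\leq 11$,
and has none when $g\geq 13$.
\end{corollary}

We do not decide whether a \textit{smooth} nontrivial extension exists in genus $12$.
The proof shows that only case (1) of Theorem \ref{thm: bound} could provide one.
The range $g\leq 11$ follows quickly from \cite{Mu}, \cite{MM} and \cite{FKPS}.

The closest earlier work is that of Sernesi \cite{Se},
who bounded the genus of a general curve moving in a pencil
on various classes of non-ruled surfaces.
For example, he obtained $g\leq 19$ for a class of surfaces of general type.
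The inequality in Proposition \ref{prop: inequality}
and the idea of deriving it by deforming a fibration are due to him.
We give a short proof that covers rational surfaces too.
Our treatment of rational surfaces follows the numerical method of
B.~Segre and Verra (see \cite{Ve}),
with this inequality replacing any assumption on the position of the base points.
The parity argument is a case of the theory of theta characteristics
of Mumford \cite{Mum} and Harris \cite{Har}.

The plan is as follows.
In \S \ref{sec: moving} we prove the basic inequality.
Theorem \ref{thm: bound} is proved in \S \ref{sec: bound},
and Theorem \ref{thm: existence} in \S \ref{sec: double plane}.
In \S \ref{sec: extension} we deduce Theorem \ref{thm: main} and Corollary \ref{cor: smooth}.
We use the classification of surfaces \cite{BHPV} freely.

\section{General curves moving on a surface}\label{sec: moving}

In this section we fix the meaning of ``very general''
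and derive a numerical constraint on a surface
where such a curve moves in a net.

\subsection{Very general curves}\label{ssec: very general}

Consider the morphisms $f\colon X\to\proj^{1}$
with $X$ a smooth projective surface
and $f^{-1}(0)$ a smooth connected curve of genus $g$.
By the theory of Hilbert schemes,
they all occur in countably many families
$\mathcal{X}\to B\times\proj^{1}$,
where $B$ is a smooth variety and $\mathcal{X}\to B$ is smooth and projective.
Taking the fiber over $0$ defines a map $B\to\Mg$.
Its critical values are not Zariski dense, by generic smoothness.

We require that a very general curve $C$ has the following properties.
\begin{enumerate}
\item[(a)] $C$ has no nontrivial automorphism, and its Jacobian is simple.
\item[(b)] $[C]$ is outside the closure of the set of critical values of each $B\to\Mg$.
\item[(c)] $C$ satisfies the Gieseker-Petri theorem (see \cite{ACGH}).
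\end{enumerate}
By (c) and the base point free pencil trick,
every line bundle $A$ on $C$ satisfies
\begin{equation}\label{eqn: BN}
h^{0}(A)\,h^{1}(A)\leq g,
\end{equation}
\begin{equation}\label{eqn: Petri}
h^{0}(A)\geq 2 \; \Longrightarrow \; h^{0}(K_{C}-2A)=0.
\end{equation}
Riemann-Roch and \eqref{eqn: BN} give, for $p\geq 1$,
\begin{equation}\label{eqn: degree}
h^{0}(A)\geq p \; \Longrightarrow \; \deg A\geq g+p-1-g/p.
\end{equation}

For the rest of \S \ref{sec: moving},
$C$ is a very general curve on a smooth projective surface $S$,
and $\dim|C|\geq 2$.
Since $|C|$ has an integral member,
it has no fixed component and is not composed with a pencil.
Thus it defines a generically finite rational map, and $C$ is nef and big.

\begin{lemma}\label{lem: irregular}
If $q(S)>0$, then $S$ is birational to $C\times\proj^{1}$,
and $C$ has degree $1$ on the fibers of the ruling.
\end{lemma}

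\begin{proof}
By Ramanujam vanishing, $H^{1}(\OO_{S})\to H^{1}(\OO_{C})$ is injective.
Hence ${\rm Pic}^{0}(S)\to {\rm Pic}^{0}(C)$ has finite kernel,
and $q(S)=g$ by (a).
The exact sequence
\begin{equation*}
0\to H^{0}(K_{S})\to H^{0}(K_{S}+C)\to H^{0}(K_{C})\to H^{1}(K_{S})\to 0
\end{equation*}
then gives $h^{0}(K_{S}+C)=p_{g}(S)$.
If $p_{g}(S)>0$, the left side is at least $p_{g}(S)+\dim|C|$.
So $p_{g}(S)=0$ and $\chi(\OO_{S})=1-g<0$.
Therefore $S$ is birationally ruled over a curve of genus $g$.
The curve $C$ dominates the base,
with degree $1$ by the Hurwitz formula.
\end{proof}

\subsection{The basic inequality}\label{ssec: inequality}

\begin{lemma}\label{lem: restriction}
The restriction map
$H^{0}(\Omega_{S}^{1}(K_{S}+C))\to H^{0}(2K_{C})$
is zero.
\end{lemma}

\begin{proof}
Choose a pencil in $|C|$ containing $C$,
and resolve its base points by $\pi\colon X\to S$.
As $C$ is smooth, all base points, including the infinitely near ones, have multiplicity $1$.
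We obtain $f\colon X\to\proj^{1}$ whose fiber $F=f^{-1}(0)$ is the strict transform of $C$,
and $K_{X}+F=\pi^{\ast}(K_{S}+C)$.
A section $\sigma$ of $\Omega_{S}^{1}(K_{S}+C)$ thus gives a section
$\bar{\sigma}$ of $\Omega^{1}_{X/\proj^{1}}(K_{X}+F)$.
Let $\sigma_{C}\in H^{0}(2K_{C})$ be the image of $\sigma$.

Realize $f$ as the member over $b\in B$ of one of the families in \S \ref{ssec: very general}.
A tangent vector $v\in T_{b}B$ gives a first order deformation of $X$ over $\proj^{1}$.
Its cotangent sequence defines a class
$\xi_{v}\in {\rm Ext}^{1}(\Omega^{1}_{X/\proj^{1}}, \OO_{X})$,
which restricts on $F$ to the Kodaira-Spencer class $\kappa(v)\in H^{1}(T_{C})$.
Therefore the Serre pairing $\langle \kappa(v), \sigma_{C}\rangle\in H^{1}(K_{C})$
is the restriction of $\xi_{v}\cdot\bar{\sigma}\in H^{1}(K_{X}+F)$.
In the exact sequence
\begin{equation*}
H^{1}(K_{X}+F)\to H^{1}(K_{F})\to H^{2}(K_{X})\to 0,
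\end{equation*}
the last two spaces have dimension $1$, so the first map vanishes.
Hence $\langle \kappa(v), \sigma_{C}\rangle=0$ for all $v$.
By (b), the classes $\kappa(v)$ fill $H^{1}(T_{C})$.
It follows that $\sigma_{C}=0$.
\end{proof}

\begin{proposition}[cf.~\cite{Se}]\label{prop: inequality}
If $q(S)=0$, then
\begin{equation}\label{eqn: basic}
2g-2+K_{S}\cdot C+2K_{S}^{2}\leq 10\chi(\OO_{S}).
\end{equation}
\end{proposition}

\begin{proof}
By Riemann-Roch,
\begin{equation*}
\chi(T_{S}(-C))=2g-2+K_{S}\cdot C+2K_{S}^{2}-10\chi(\OO_{S}).
\end{equation*}
So it is enough to prove that $H^{2}$ and $H^{0}$ of $T_{S}(-C)$ vanish.

The space $H^{2}(T_{S}(-C))$ is dual to $H^{0}(\Omega_{S}^{1}(K_{S}+C))$.
Let $\sigma$ be an element of the latter,
and let $U\subset|C|$ be the open set of smooth members.
The very general member of $U$ is again a very general curve.
By Lemma \ref{lem: restriction} and continuity,
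$\sigma$ annihilates the tangent lines of all members of $U$.
Since the map defined by $|C|$ is generically finite,
a general point of $S$ lies on two members of $U$ with distinct tangent lines.
Hence $\sigma=0$.

Suppose that $T_{S}(-C)$ has a nonzero section.
Its restriction to a general $C'\in U$ is nonzero.
Since $T_{C'}(-C')$ has negative degree, this restriction splits the sequence
\begin{equation*}
0\to T_{C'}(-C')\to T_{S}(-C')|_{C'}\to\OO_{C'}\to 0.
\end{equation*}
Then the Kodaira-Spencer map of the family over $U$ vanishes at $C'$,
so all members of $U$ are isomorphic to $C$.
As $C$ has no nontrivial automorphism,
a pencil of such curves makes $S$ birational to $C\times\proj^{1}$.
This contradicts $q(S)=0$.
\end{proof}

\section{The upper bound}\label{sec: bound}

In this section we prove Theorem \ref{thm: bound}.
Let $(S, C)$ be as in that theorem.
By Lemma \ref{lem: irregular} we have $q(S)=0$.
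Thus the normal bundle $N=\OO_{C}(C)$ satisfies
\begin{equation*}
h^{0}(N)=\dim|C|\geq 4.
\end{equation*}

If $E$ is a $(-1)$-curve with $C\cdot E\leq 1$,
its contraction maps $C$ isomorphically and does not decrease $\dim|C|$.
After finitely many such contractions, the following holds:
\begin{equation}\label{eqn: reduced}
C\cdot E\geq 2 \quad \textrm{for every $(-1)$-curve $E$ on $S$}.
\end{equation}
We assume \eqref{eqn: reduced} until the last paragraph of this section.

\subsection{Rational surfaces}\label{ssec: rational}

\begin{proposition}\label{prop: rational}
The surface $S$ is not rational.
\end{proposition}

\begin{proof}
Suppose that it is.
We run the minimal model program with scaling of $C$,
starting from $(S_{1}, C_{1})=(S, C)$.
Given $(S_{i}, C_{i})$, let $m_{i}$ be the minimum of
$(C_{i}\cdot R)/(-K_{S_{i}}\cdot R)$
over the $K_{S_{i}}$-negative extremal rays $R$.
The minimum exists because these ratios lie in $\frac{1}{6}\mathbb{Z}_{\geq 0}$.
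By the cone theorem, $C_{i}+m_{i}K_{S_{i}}$ is nef.
Choose a ray attaining the minimum.
If it is spanned by a $(-1)$-curve,
we contract this curve and call the result $(S_{i+1}, C_{i+1})$.
Then $C_{i+1}$ and $C_{i+1}+m_{i}K_{S_{i+1}}$ are nef, so $m_{i+1}\geq m_{i}$.

After $n\geq 0$ contractions we reach a Mori fiber space $(S', C')$.
Put $t=m_{n+1}$.
There are two possibilities.
\begin{itemize}
\item $S'=\proj^{2}$, and $C'+tK_{S'}\equiv 0$.
\item $S'$ is a Hirzebruch surface with fiber $G$,
and $C'+tK_{S'}\equiv aG$ with $a\geq 0$.
\end{itemize}
Since $g\geq 12$, \eqref{eqn: degree} gives
$3t=\deg C'\geq 10$ in the first case and $2t=C'\cdot G\geq 7$ in the second.
So $t\geq 10/3$, and in both cases
$(C'+tK_{S'})\cdot(C'+2K_{S'})\geq 0$.

The multiplicities of $C'$ at the $n$ blown-up points are $m_{1}, \dots, m_{n}$,
and $2\leq m_{i}\leq t$ by \eqref{eqn: reduced}.
Therefore
\begin{equation*}
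(C+tK_{S})\cdot(C+2K_{S})
=(C'+tK_{S'})\cdot(C'+2K_{S'})+\sum_{i=1}^{n}(t-m_{i})(m_{i}-2)\geq 0.
\end{equation*}
On the other hand, $C\cdot(C+2K_{S})=4g-4-C^{2}$ by adjunction,
and $K_{S}\cdot(C+2K_{S})\leq 12-2g<0$ by \eqref{eqn: basic}.
We obtain
\begin{equation*}
C^{2}\leq 4g-4-\frac{10}{3}(2g-12)=36-\frac{8g}{3}\leq 4.
\end{equation*}
This contradicts \eqref{eqn: degree}, because $h^{0}(N)\geq 4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: bound}}\label{ssec: nonruled}

Since $S$ is regular and not rational,
it has a unique minimal model $\pi\colon S\to Z$, and $K_{Z}$ is nef.
Write $K_{S}=\pi^{\ast}K_{Z}+E_{1}+\cdots+E_{n}$,
where the $E_{i}$ are the total exceptional divisors.
Each $E_{i}$ contains a $(-1)$-curve and $C$ is nef,
so $C\cdot E_{i}\geq 2$ by \eqref{eqn: reduced}.
We put
\begin{equation*}
p=p_{g}(S), \qquad M=\pi^{\ast}K_{Z}|_{C}.
\end{equation*}
Then $K_{S}\cdot C\geq \deg M+2n$ and $K_{S}^{2}=K_{Z}^{2}-n$.
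Hence \eqref{eqn: basic} implies
\begin{equation}\label{eqn: minimal}
2g-2+\deg M+2K_{Z}^{2}\leq 10p+10.
\end{equation}

\begin{lemma}\label{lem: canonical}
We have $h^{0}(M)\geq p$ and $h^{1}(N)\geq p$.
If $p\geq 3$, then $Z$ is of general type.
\end{lemma}

\begin{proof}
For $j\geq 1$, the line bundle $(K_{S}-jC)|_{C}=K_{C}-(j+1)N$
has no nonzero section by \eqref{eqn: Petri}.
So a canonical form on $S$ that vanishes on $C$ vanishes there to every order, and is zero.
This gives $h^{0}(M)\geq p$ and $h^{1}(N)=h^{0}(K_{S}|_{C})\geq p$.

Suppose that $p\geq 3$ and $Z$ is not of general type.
Then $Z$ has an elliptic fibration over $\proj^{1}$.
Let $G$ be the pullback of a fiber to $S$.
By the canonical bundle formula,
$K_{S}-2G$ is linearly equivalent to an effective divisor supported in fibers.
The curve $C$ is not in a fiber.
Hence $A=G|_{C}$ has $h^{0}(A)\geq 2$,
while $K_{C}-2A=N+(K_{S}-2G)|_{C}$ is effective.
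This contradicts \eqref{eqn: Petri}.
\end{proof}

We now go through the values of $p$.

If $p\leq 1$, then \eqref{eqn: minimal} gives $g\leq 11$, which is excluded.

If $p=2$, then $\deg M\geq g/2+1$ by \eqref{eqn: degree}.
So \eqref{eqn: minimal} gives $5g/2+2K_{Z}^{2}\leq 31$.
Thus $g=12$ and $K_{Z}^{2}=0$, and we are in case (1).

Let $p\geq 3$.
We substitute Noether's inequality $K_{Z}^{2}\geq 2p-4$
and the bound \eqref{eqn: degree} for $M$ into \eqref{eqn: minimal}, and find
\begin{equation}\label{eqn: final}
3g-g/p\leq 5p+21.
\end{equation}
We also have $4p\leq h^{0}(N)h^{1}(N)\leq g$.
If $p\geq 4$, then $g\geq 16$,
whereas \eqref{eqn: final} gives $11g/4\leq 5g/4+21$, that is, $g\leq 14$.
Therefore $p=3$, and \eqref{eqn: final} gives $g\leq 13$.

For $g=12, 13$ and $p=3$, the bound \eqref{eqn: BN} forces
$h^{0}(N)=4$ and $h^{1}(N)=3$.
Hence $C^{2}=g$ and $K_{S}\cdot C=g-2$.
By \eqref{eqn: degree} we have $\deg M\geq g-2$, so $n=0$ and $S=Z$.
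Now \eqref{eqn: minimal} reads $2K_{Z}^{2}\leq 44-3g$.
Together with $K_{Z}^{2}\geq 2$, this gives cases (2) and (3).

Finally, in these two cases, consider the surface before we arranged \eqref{eqn: reduced}.
There we already had $C^{2}\geq g$, by \eqref{eqn: degree} applied to $N$.
The contraction of $E$ increases $C^{2}$ by $(C\cdot E)^{2}$.
So only curves disjoint from $C$ were contracted,
and $C^{2}$ and $\dim|C|$ did not change.
This proves Theorem \ref{thm: bound}.
\qed

\section{Double planes}\label{sec: double plane}

In this section we prove Theorem \ref{thm: existence}.
Let $C$ be a very general curve of genus $g=12$ or $13$.

\subsection{Plane models and parity}\label{ssec: parity}

The Brill-Noether locus $W^{2}_{g-2}(C)$ is nonempty of dimension $g-12$.
Let $A$ be a general point of it, and put $L=K_{C}-A$.
Then $h^{0}(A)=3$, $h^{0}(L)=4$ and $\deg L=g$.
By Eisenbud-Harris \cite{EH1}, a general $g^{r}_{d}$ on a general curve
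is very ample if $r\geq 3$,
and is base point free and maps the curve birationally onto a nodal curve if $r=2$.
Thus $L$ is very ample,
and $A$ defines the normalization $\nu\colon C\to\Gamma\subset\proj^{2}$
of a curve of degree $g-2$ with $\delta$ nodes, where
\begin{equation*}
\delta=24 \quad (g=12), \qquad \delta=32 \quad (g=13).
\end{equation*}
Let $x_{1}, \dots, x_{\delta}$ be the nodes and $\nu^{-1}(x_{i})=\{p_{i}, q_{i}\}$.
We fix a basis of the fiber of $\OO_{\proj^{2}}(4)$ at each $x_{i}$.
Then a section $s$ of $4A$ has well-defined values $s(p_{i}), s(q_{i})\in\mathbb{C}$.

\begin{proposition}\label{prop: parity}
There exists a nonzero $s\in H^{0}(4A)$ with $s(p_{i})=-s(q_{i})$ for all $i$.
\end{proposition}

\begin{proof}
The line bundle $4A$ is nonspecial, so $W=H^{0}(4A)$ has dimension $3g-7$.
When $g=12$, we impose $24$ conditions on a space of dimension $29$,
and there is a nonzero solution.

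Let $g=13$. Then $\dim W=32=\delta$.
Consider the linear forms
\begin{equation*}
u_{i}(s)=s(p_{i})-s(q_{i}), \qquad v_{i}(s)=s(p_{i})+s(q_{i})
\end{equation*}
on $W$.
Since $\Gamma$ has degree $11$, we have $\omega_{\Gamma}\simeq\OO_{\Gamma}(8)$,
and so $8A\simeq K_{C}+\sum_{i}(p_{i}+q_{i})$.
A local generator of $\omega_{\Gamma}$ at $x_{i}$ has opposite nonzero residues at $p_{i}$ and $q_{i}$.
Hence the residue theorem for $s^{2}$ gives constants $c_{i}\ne 0$, independent of $s$, such that
\begin{equation}\label{eqn: residue}
\sum_{i}c_{i}u_{i}(s)v_{i}(s)=\sum_{i}c_{i}\bigl(s(p_{i})^{2}-s(q_{i})^{2}\bigr)=0
\end{equation}
for every $s\in W$.

Suppose that the assertion is false.
Then $v_{1}, \dots, v_{32}$ are coordinates on $W$,
and we can write $c_{i}u_{i}=\sum_{j}a_{ij}v_{j}$.
By \eqref{eqn: residue}, the $32\times 32$ matrix $(a_{ij})$ is skew-symmetric.
Its kernel therefore has even dimension.
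But this kernel is the common zero locus of the $u_{i}$, which is
\begin{equation*}
H^{0}(\OO_{\Gamma}(4))=H^{0}(\OO_{\proj^{2}}(4)),
\end{equation*}
of dimension $15$.
This is a contradiction.
\end{proof}

For $g=13$, the solution $s$ is a section of the theta characteristic on $\Gamma$
obtained from $\OO_{\Gamma}(4)$ by changing the sign of the gluing at every node.

\subsection{Construction of the surface}\label{ssec: surface}

\begin{proposition}\label{prop: surface}
There exists a smooth projective surface $S\supset C$
with $q(S)=0$ and $\OO_{C}(C)\simeq L$.
\end{proposition}

\begin{proof}
Let $s$ be as in Proposition \ref{prop: parity}.
Its square descends to a section of $\OO_{\Gamma}(8)$,
so $s^{2}=\nu^{\ast}f$ for an octic form $f$.
The form $f$ is not a square.
Otherwise $s$ would be the pullback of a quartic form,
and so would vanish at all $p_{i}$ and $q_{i}$.
This is impossible because $\deg 4A=4g-8<2\delta$.

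Let $I$ be the set of indices with $s(p_{i})=0$.
For $i\in I$, the form $f$ vanishes to order $\geq 2$ on both branches of $\Gamma$ at $x_{i}$.
Hence it has multiplicity $\geq 2$ there.
Let $P\to\proj^{2}$ be the blow-up at the points $x_{i}$, $i\in I$.
We write $e$ for the sum of the exceptional curves
and $h$ for the pullback of the class of a line.
The map $\nu$ lifts to $\nu'\colon C\to P$,
and $\nu'^{\ast}e=\sum_{i\in I}(p_{i}+q_{i})$.
Dividing by equations of $2e$ and $e$ respectively, we obtain from $f$ and $s$ sections
\begin{equation*}
f'\in H^{0}(P, 8h-2e), \qquad s'\in H^{0}(C, \nu'^{\ast}(4h-e)),
\end{equation*}
with $s'^{2}=\nu'^{\ast}f'$.

Let $T$ be the double cover $w^{2}=f'$ of $P$, inside the total space of $\OO_{P}(4h-e)$.
This is an integral Gorenstein surface,
and $\omega_{T}$ is the pullback of $K_{P}+4h-e=h$.
The map $(\nu', s')\colon C\to T$ is an immersion because $\nu'$ is.
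It is injective because $s'(p_{i})=-s'(q_{i})\ne 0$ for $i\notin I$.
So $C$ is embedded in $T$.
Moreover, $T$ is smooth at the points of $C$ where $s'\ne 0$.

Let $\mu\colon S_{0}\to T$ be the minimal resolution of the normalization of $T$.
Then $C$ lifts to an embedded curve in $S_{0}$.
Write $K_{S_{0}}=\mu^{\ast}\omega_{T}-\Delta$,
where $\Delta$ is supported over the singular locus of $T$.
The divisor $\Delta$ is effective by the negativity lemma:
its pushforward to the normalization is the conductor,
and $-\Delta$ is nef on the exceptional curves.
Since $C$ is not a component of $\Delta$, the divisor $\Delta|_{C}$ is effective,
and adjunction gives
\begin{equation*}
\OO_{C}(C)=K_{C}-A+\Delta|_{C}=L+\Delta|_{C}.
\end{equation*}
We blow up the points of $\Delta|_{C}$ successively on the strict transforms of $C$,
each as many times as its multiplicity.
On the resulting surface $S$ we have $\OO_{C}(C)\simeq L$.

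It remains to compute $q(S)$.
The preimage in $S$ of a general line of $\proj^{2}$
is a smooth nef and big curve of genus $\leq 3$.
By Ramanujam vanishing, $q(S)\leq 3$.
The curve $C$ is also nef and big,
so ${\rm Pic}^{0}(S)\to {\rm Pic}^{0}(C)$ has finite kernel.
As the Jacobian of $C$ is simple of dimension $g>3$, we conclude that $q(S)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: existence}}\label{ssec: proof existence}

Let $S$ be as in Proposition \ref{prop: surface}.
Since $q(S)=0$, the sequence
\begin{equation*}
0\to H^{0}(\OO_{S})\to H^{0}(\OO_{S}(C))\to H^{0}(L)\to 0
\end{equation*}
is exact.
Thus $|C|$ is base point free and defines a morphism $\varphi\colon S\to\proj^{4}$.
There is a hyperplane $H$ with $\varphi^{\ast}H=C$,
and $C\to H$ is the embedding by $L$.
Every nonempty scheme-theoretic fiber of $\varphi$ over $H$ is therefore a reduced point.
It follows that $\varphi$ is a closed immersion over a neighborhood of $H$.
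So $\Sigma=\varphi(S)$ is a surface of degree $g$, birational to $S$,
and $\Sigma\cap H\simeq C$ as schemes.

Suppose that $\Sigma$ is covered by lines.
Since it is neither a plane nor a quadric,
only one line passes through a general point.
Hence $\Sigma$ is birational to $D\times\proj^{1}$,
where the curve $D$ parametrizes these lines.
Intersection with $H$ defines a map $D\to C$.
This map is not constant, because $\Sigma$ is smooth along $C$
and so is not a cone with vertex on $C$.
Then $q(S)=g(D)>0$, a contradiction.
Thus the extension $\Sigma$ is nontrivial.
\qed

\section{Extensions of general curves}\label{sec: extension}

In this section we treat the small genera
and pass from very general curves to general ones.

\subsection{The case $g\leq 11$}\label{ssec: small}

\begin{proposition}\label{prop: small}
For $4\leq g\leq 11$, a general curve of genus $g$ has a smooth nontrivial extension.
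\end{proposition}

\begin{proof}
For $g\ne 10$, the curve is a hyperplane section of a smooth $K3$ surface (\cite{Mu}, \cite{MM}).

For $g=10$, let $(Y, \Lambda)$ be a polarized $K3$ surface of genus $11$
with ${\rm Pic}(Y)=\mathbb{Z}\Lambda$.
Let $S$ be its blow-up at a very general point, with exceptional curve $E$.
By Steffens \cite{St}, the Seshadri constant of $\Lambda$ at this point
is at least $\lfloor\sqrt{20}\rfloor=4$.
So an irreducible curve of class $a\Lambda-bE$ other than $E$ has $b\leq 5a$.
The class $R=\Lambda-3E$ therefore has degree $\geq 3$ on every curve, and $R^{2}=11$.
Reider's theorem \cite{Re} says that, for $R$ nef with $R^{2}\geq 10$,
the divisor $K_{S}+R$ is very ample unless some nonzero effective divisor has $R$-degree $\leq 2$.
Hence $\Lambda-2E=K_{S}+R$ is very ample.

A general member of $|\Lambda-2E|$ is the normalization of a $1$-nodal curve in $|\Lambda|$.
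As $Y$ and the point vary, these nodal curves depend on $19+2+8=29$ parameters.
So they are dense in a component of the universal Severi variety
of $1$-nodal curves on $K3$ surfaces of genus $11$.
Every such component dominates $\mathcal{M}_{10}$,
by Flamini-Knutsen-Pacienza-Sernesi \cite{FKPS}.
Since very ampleness is an open condition in this family, the assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm: main} and Corollary \ref{cor: smooth}}\label{ssec: proof}

Let $\Sigma\subset\proj^{N}$ be an extension of $C$.
We may assume that $\Sigma$ spans $\proj^{N}$.
It is smooth along $C$, so $C$ lies on a resolution $S$ of $\Sigma$,
with $C^{2}=\deg\Sigma$ and $\dim|C|\geq N$.

\begin{lemma}\label{lem: constructible}
The curves having a nontrivial extension form a constructible subset of $\Mg$.
The same holds for smooth nontrivial extensions.
\end{lemma}

\begin{proof}
By Hartshorne \cite{Ha1}, if $C^{2}>4g+5$,
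then $S$ is birationally ruled with $C$ as a section.
In that case $\Sigma$ is covered by lines.
So nontrivial extensions have bounded degree and bounded $N$,
and hence form a bounded family.
In this family, having a smooth hyperplane section of genus $g$,
containing only finitely many lines, and being smooth
are constructible conditions.
The lemma follows from Chevalley's theorem.
\end{proof}

By Lemma \ref{lem: constructible},
it suffices to prove both statements for a very general curve $C$.
The existence assertions are Proposition \ref{prop: small} and Theorem \ref{thm: existence}.

Conversely, let $\Sigma$ be a nontrivial extension of $C$, with $g\geq 12$.
As $C$ is not a plane curve, we have $\dim|C|\geq N\geq 4$.
If $q(S)>0$, the fibers of the ruling in Lemma \ref{lem: irregular}
would map to lines covering $\Sigma$.
So $q(S)=0$, and Theorem \ref{thm: bound} gives $g\leq 13$.
This proves Theorem \ref{thm: main}.

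Suppose moreover that $\Sigma=S$ is smooth,
and that we are in case (2) or (3) of Theorem \ref{thm: bound}.
Since $C$ is ample, $S$ is minimal.
It is embedded in $\proj^{4}$ with degree $g$,
and $K_{S}\cdot C=g-2$ and $\chi(\OO_{S})=4$.
The double point formula (\cite{Ha2}, Appendix A, Example 4.1.3) gives
\begin{equation*}
2K_{S}^{2}=g^{2}-10g-5(g-2)+48.
\end{equation*}
Thus $K_{S}^{2}=11$ for $g=12$ and $K_{S}^{2}=16$ for $g=13$.
Both values contradict Theorem \ref{thm: bound}.
Hence only case (1) can occur, and in particular $g=12$.
This proves Corollary \ref{cor: smooth}.
\qed

\begin{thebibliography}{99}

\bibitem{ACGH}
E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris,
\textit{Geometry of algebraic curves I}. Springer, 1985.

\bibitem{BHPV}
W.~Barth, K.~Hulek, C.~Peters, A.~Van de Ven,
\textit{Compact complex surfaces}. 2nd ed., Springer, 2004.

\bibitem{CHM}
C.~Ciliberto, J.~Harris, R.~Miranda,
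\textit{On the surjectivity of the Wahl map}. Duke Math. J. \textbf{57} (1988).

\bibitem{EH1}
D.~Eisenbud, J.~Harris,
\textit{Divisors on general curves and cuspidal rational curves}. Invent. Math. \textbf{74} (1983).

\bibitem{EH2}
D.~Eisenbud, J.~Harris,
\textit{The Kodaira dimension of the moduli space of curves of genus $\geq 23$}.
Invent. Math. \textbf{90} (1987).

\bibitem{Fa}
G.~Farkas,
\textit{Non-abelian Brill-Noether divisors and the Kodaira dimension of
$\overline{\mathcal{M}}_{19}$ and $\overline{\mathcal{M}}_{20}$}. arXiv:2612.45211.

\bibitem{FJP}
G.~Farkas, D.~Jensen, S.~Payne,
\textit{The Kodaira dimensions of $\overline{\mathcal{M}}_{22}$ and $\overline{\mathcal{M}}_{23}$}.
Cambridge J. Math.

\bibitem{FV}
G.~Farkas, A.~Verra,
\textit{The moduli space of curves of genus $16$ is uniruled}. arXiv:2610.12364.

\bibitem{FKPS}
F.~Flamini, A.~L.~Knutsen, G.~Pacienza, E.~Sernesi,
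\textit{Nodal curves with general moduli on $K3$ surfaces}. Comm. Algebra \textbf{36} (2008).

\bibitem{Har}
J.~Harris,
\textit{Theta-characteristics on algebraic curves}. Trans. Amer. Math. Soc. \textbf{271} (1982).

\bibitem{HM}
J.~Harris, D.~Mumford,
\textit{On the Kodaira dimension of the moduli space of curves}. Invent. Math. \textbf{67} (1982).

\bibitem{Ha1}
R.~Hartshorne,
\textit{Curves with high self-intersection on algebraic surfaces}.
Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem{Ha2}
R.~Hartshorne, \textit{Algebraic geometry}. Springer, 1977.

\bibitem{Lo}
A.~F.~Lopez,
\textit{On the extendability of projective varieties: a survey}.
In: The art of doing algebraic geometry, Birkh\"auser, 2023.

\bibitem{MM}
S.~Mori, S.~Mukai,
\textit{The uniruledness of the moduli space of curves of genus $11$}.
In: Lecture Notes in Math. \textbf{1016}, Springer, 1983.

\bibitem{Mu}
S.~Mukai,
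\textit{Curves, $K3$ surfaces and Fano $3$-folds of genus $\leq 10$}.
In: Algebraic geometry and commutative algebra I, Kinokuniya, 1988.

\bibitem{Mum}
D.~Mumford,
\textit{Theta characteristics of an algebraic curve}.
Ann. Sci. \'Ecole Norm. Sup. \textbf{4} (1971).

\bibitem{Re}
I.~Reider,
\textit{Vector bundles of rank $2$ and linear systems on algebraic surfaces}.
Ann. of Math. \textbf{127} (1988).

\bibitem{Se}
E.~Sernesi,
\textit{General curves on algebraic surfaces}. J. Reine Angew. Math. \textbf{700} (2015).

\bibitem{St}
A.~Steffens,
\textit{Remarks on Seshadri constants}. Math. Z. \textbf{227} (1998).

\bibitem{Ve}
A.~Verra,
\textit{Rational parametrizations of moduli spaces of curves}.
In: Handbook of moduli III, International Press, 2013.

\bibitem{Wa}
J.~Wahl,
\textit{The Jacobian algebra of a graded Gorenstein singularity}. Duke Math. J. \textbf{55} (1987).

\end{thebibliography}

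\end{document}
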